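\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Chat}{\hat{\mathbb{C}}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Bif}{\mathrm{Bif}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Every Continuum Appears in the Mandelbrot Set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The magnifications of the Mandelbrot set about almost any boundary point, in the sense of harmonic measure, accumulate in the Hausdorff topology on every continuum of the Riemann sphere that contains $0$ and $\infty$. Each continuum is seen, to any given accuracy, during a positive proportion of the zoom, and the same is true of the corresponding quadratic Julia set. All of these continua also appear at a generic point of the bifurcation locus of any one-parameter family of polynomials.
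\end{abstract}

\maketitle

Let $f$ be a rational map of degree at least two with an attracting fixed point at $\infty$. As in \cite{Lindsey}, we write $\cL(f)$ for the basin of $\infty$, $\cK(f)$ for its complement, and $\cJ(f)=\partial\cK(f)$ for the Julia set. The Mandelbrot set is
$$\cM=\{c\in\C \mid 0\in\cK(f_c)\},\qquad f_c(z)=z^2+c.$$
The Hausdorff distance $d_H$ is always taken in the spherical metric. We call a set $Z\subset\C$ \emph{universal at} a point $z\in Z$ if every continuum in $\Chat$ containing $0$ and $\infty$ is the Hausdorff limit of a sequence of magnifications
$$e^{t_n}(Z-z),\qquad t_n\to+\infty.$$
When $Z$ is itself a nondegenerate continuum, no other limits are possible.

Lindsey \cite{Lindsey}, confirming a conjecture of Thurston, approximated an arbitrary Jordan curve by Julia sets of polynomials of growing degree. She then proposed the study of the shapes available in a fixed degree. We show that, under magnification, degree two already produces every connected shape, and so does the Mandelbrot set.

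Theorem \ref{t:main}, the main result, says that for almost every $c\in\partial\cM$ with respect to harmonic measure, both $\cM$ and $\cJ(f_c)$ are universal at $c$. Moreover, each continuum is approximated for a set of $t$ of positive lower density. By Corollary \ref{c:mobius}, the Hausdorff limits of the M\"obius images of $\cM$, or of one such Julia set, are exactly the continua in $\Chat$. Theorem \ref{t:bif} proves universality at a generic point of the bifurcation locus of any one-parameter family of rational maps for which $\infty$ is an attracting fixed point. These results rest on Theorem \ref{t:cascade}, a lemniscate theorem for compositions of unicritical polynomials whose critical values are confined to a given set. Theorem \ref{t:rich} shows that a suitably recurrent critical point realizes all of these compositions. Related work is described in the last section.

\section{Cascades of unicritical polynomials}

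Fix an integer $k\ge2$. A \emph{fold} is a polynomial $q(z)=a(z-b)^k+x$ with $a\neq0$; its only finite critical value is $x$. A \emph{cascade} is a composition of finitely many folds and nonconstant affine maps. For a closed set $X\subset\C$, let $\cC(X)$ be the set of cascades whose finite critical values all lie in $X$. By the chain rule, for cascades $P$ and $Q$,
\begin{equation}\label{e:chain}
P\circ Q\in\cC(X)\iff P\in\cC(X)\ \text{ and }\ Q\in\cC(P^{-1}(X)).
\end{equation}
Convergence of functions will always be locally uniform. The open disk of radius $r$ about $z$ is $B_r(z)$, and $\D=B_1(0)$. For closed sets $X_n\subset\C$, we denote by $\liminf X_n$ the closed set of points $z\in\C$ with $\dist(z,X_n)\to0$.

\begin{lemma}\label{l:stable}
Let $Y\subset\liminf X_n$ be closed and let $Q\in\cC(Y)$. Then there are $Q_n\in\cC(X_n)$, for large $n$, such that $Q_n\to Q$ and $Q^{-1}(Y)\subset\liminf Q_n^{-1}(X_n)$.
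\end{lemma}

\begin{proof}
By Hurwitz's theorem, the inclusion follows from the convergence. We use induction on the number of folds, the affine case being trivial. Write $Q=P\circ q$, where $q$ is a fold with critical value $x$. By \eqref{e:chain} and the induction hypothesis, there are $P_n\in\cC(X_n)$ tending to $P$ and points $x_n\in P_n^{-1}(X_n)$ tending to $x$. Take $Q_n=P_n\circ(q+x_n-x)$.
\end{proof}

We first study cascades whose critical values avoid a topological disk. An \emph{analytic Jordan domain} is a bounded domain whose boundary is a regular real-analytic Jordan curve. Fix such a domain $D$ and put $E=\C\setminus D$. A \emph{configuration} is a pair $(U,\varphi)$, where $U$ is a nonempty finite union of analytic Jordan domains with disjoint closures and $\varphi$ maps each of them conformally onto $D$. It is \emph{attainable} if there are $P_n\in\cC(E)$ such that
$$P_n\to\varphi \text{ on } U\qquad\text{and}\qquad \C\setminus U\subset\liminf P_n^{-1}(E).$$
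Attainability has the following properties.
\begin{enumerate}
\item[(a)] The configuration $(D,\mathrm{id})$ is attainable.
\item[(b)] If $(U,\varphi)$ is attainable and $Q$ is a cascade with no critical value in $\overline U$, then $(Q^{-1}(U),\varphi\circ Q)$ is attainable.
\item[(c)] Let $(U,\varphi)$ be a configuration and let $(U_n,\varphi_n)$ be attainable. Suppose that each compact subset of $U$ lies in $U_n$ for large $n$, that $\varphi_n\to\varphi$ on $U$, and that $\liminf(\C\setminus U_n)$ contains a dense subset of $\C\setminus U$. Then $(U,\varphi)$ is attainable.
\end{enumerate}
Here (b) follows from Lemma \ref{l:stable} and \eqref{e:chain}, and (c) from a diagonal argument. If $\Phi$ is holomorphic and injective near $\overline U$, we write $\Phi_*(U,\varphi)=(\Phi(U),\varphi\circ\Phi^{-1})$. Let $F_{j,a}$ be the time-one map of the differential equation $\dot z=az^j$.

\begin{lemma}\label{l:flow}
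For each integer $j\ge0$ and each $R>0$ there is $\eta>0$ with the following property. If $a\in\C$, $|a|<\eta$, and $(U,\varphi)$ is attainable with $U\subset B_R(0)$, then $(F_{j,a})_*(U,\varphi)$ is attainable.
\end{lemma}

\begin{proof}
If $j\le1$ or $a=0$, the map $F_{j,a}$ is affine and (b) applies. Otherwise put $r=j-1$ and consider the fold
$$h(z)=\frac{e^{2\pi i/r}}{k}\left((1+z)^k-1\right).$$
It has a parabolic fixed point at $0$ and only one finite critical point, $-1$. By the Leau--Fatou theory \cite[\S10]{MilnorBook}, there is exactly one cycle of attracting petals, and its basin contains $-1$. Hence
$$h^r(z)=z+bz^{r+1}+O(z^{r+2}),\qquad |h^i(-1)|\ge\kappa\, i^{-1/r}\quad(i\ge1),$$
for some $b\neq0$ and $\kappa>0$. Choose $\epsilon_n$ with $nb\epsilon_n^r=-a$, and set $Q_n(z)=h^{rn}(\epsilon_nz)/\epsilon_n$. The critical values of this cascade are the points $h^i(-1)/\epsilon_n$ with $1\le i\le rn$. Their moduli are at least
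$$\kappa\,(rn)^{-1/r}\,|nb/a|^{1/r}=\kappa\,|b/(ra)|^{1/r}.$$
Take $\eta$ so small that this number exceeds $R$ and that $F_{j,a}$ is defined near $\overline{B_R(0)}$. By (b), the configurations $(Q_n^{-1}(U),\varphi\circ Q_n)$ are attainable.

Now $Q_n$ is the $n$th iterate of a map $z\mapsto z-az^j/n+o(1/n)$, with an error that is uniform on bounded sets. By the convergence of Euler's method, $Q_n\to F_{j,-a}$ on the domain of definition of $F_{j,-a}$, which is the complement of $r$ rays. Thus each compact subset of $F_{j,a}(U)$ lies in $Q_n^{-1}(U)$ for large $n$. Each point outside $F_{j,a}(\overline U)$ and off these rays lies outside $Q_n^{-1}(U)$ for large $n$. The lemma follows from (c).
\end{proof}

The next proof adapts the method of Anders\'en--Lempert \cite{AL} and Forstneri\v c--Rosay \cite{FR} for approximating isotopies by automorphisms of $\C^n$.

\begin{lemma}\label{l:attain}
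Every configuration is attainable.
\end{lemma}

\begin{proof}
Let $(U,\varphi)$ be attainable. Let $\Phi_t$, $0\le t\le1$, be injective holomorphic maps of a fixed neighborhood of $\overline U$, depending smoothly on $t$, with $\Phi_0=\mathrm{id}$. We claim that $(\Phi_1)_*(U,\varphi)$ is attainable.

In that neighborhood choose compact sets $K$ and $K'$, each a finite union of disjoint closed Jordan domains, with $\overline U\subset\operatorname{int}K$ and $K\subset\operatorname{int}K'$. The vector field $\xi_t=\dot\Phi_t\circ\Phi_t^{-1}$ is holomorphic near $\Phi_t(K')$, and this set has connected complement. By Runge's theorem and compactness, for any $\epsilon>0$ there is a polynomial vector field $p_t$, piecewise constant in $t$, with $|p_t-\xi_t|<\epsilon$ on $\Phi_t(K')$. Apply Gronwall's inequality with the local Lipschitz constant of $\xi_t$. For small $\epsilon$ it shows that the flow of $p_t$ is defined on $K$ up to time one and stays within $O(\epsilon)$ of $\Phi_t$.

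By the Lie product formula, the time-one map of $p_t$ is a uniform limit on $K$ of compositions of maps $F_{j,a}$. In these compositions $j$ is bounded, the coefficients $a$ tend uniformly to $0$, and all intermediate images of $K$ stay in a fixed disk. Lemma \ref{l:flow} therefore eventually applies to every factor. We obtain injective holomorphic maps $\Psi_n$, converging to $\Phi_1$ uniformly on $K$, such that $(\Psi_n)_*(U,\varphi)$ is attainable. The claim follows from (c).

Any two configurations with the same number $m$ of components are joined by finitely many such isotopies. To see this, fix a conformal map $\chi$ of $\D$ onto $D$. Composing $\chi$ with the branches of $\varphi^{-1}$ describes a configuration by $m$ maps $\chi_i$, which extend univalently to a disk of radius greater than one and have disjoint images there. Deform them through $\chi_i(s\zeta)$, where $s$ decreases from $1$ to a small $s_0$, and then through
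$$\chi_i(0)+\frac{\chi_i(us_0\zeta)-\chi_i(0)}{u},$$
where $u$ decreases from $1$ to $0$. The result is a tuple of affine maps with small disjoint images. Two such tuples can be joined, because the space of $m$-tuples of distinct points of $\C$ is connected.

So if one configuration with $m$ components is attainable, all of them are. This holds for $m=1$ by (a). It passes from $m$ to $km$ by (b). It passes from $m\geq2$ to $m-1$ by (c), on letting one component shrink to a point.
\end{proof}

We now pass from the complement of a Jordan domain to more general sets. The first step is a version of Koebe's square root argument for the Riemann mapping theorem.

\begin{lemma}\label{l:koebe}
Let $Y\subset\C$ be a closed set with bounded complement, let $V$ be a component of $\C\setminus Y$, and let $r>0$. There are a cascade $Q\in\cC(Y)$ and an analytic Jordan domain $D$ such that $\C\setminus D\subset Q^{-1}(Y)$ and $Q$ maps some open hyperbolic ball of radius $r$ in $D$ into $V$.
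\end{lemma}

\begin{proof}
Start with $Y_0=Y$, a round disk $D_0\supset\C\setminus Y$, and a univalent map $h_0:\D\to V$. Suppose that $Y_n$, $D_n$ and $h_n:\D\to D_n\setminus Y_n$ have been defined. If the hyperbolic ball of radius $r$ about $h_n(0)$ in $D_n$ misses $Y_n$, stop. Otherwise choose a point $x\in Y_n$ in this ball, let $q_n(z)=z^k+x$, and put
$$Y_{n+1}=q_n^{-1}(Y_n),\qquad D_{n+1}=q_n^{-1}(D_n).$$
Then $D_{n+1}$ is an analytic Jordan domain. Since $h_n$ omits $x$, it has a lift $h_{n+1}$ with $q_n\circ h_{n+1}=h_n$.

In suitable conformal coordinates, $q_n:D_{n+1}\to D_n$ is the map $\zeta\mapsto\zeta^k$ of $\D$. At points whose image is within hyperbolic distance $r$ of $0$, this map contracts the hyperbolic metric by a factor at most $\theta=\theta(r,k)<1$. The hyperbolic norm of $h_n'(0)$ is therefore multiplied by at least $1/\theta$ at each step. By the Schwarz lemma it is at most one, so the process stops at some $n$. Take $D=D_n$ and $Q=q_0\circ\dots\circ q_{n-1}$. The image of the final ball under $Q$ is connected, misses $Y$, and contains $h_0(0)$. Hence it lies in $V$.
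\end{proof}

Call a closed set $X\subset\C$ \emph{self-similar} if it contains a nonzero point and $\rho X=X$ for some $\rho\in\C$ with $|\rho|>1$.

\begin{lemma}\label{l:solid}
Let $X$ be self-similar and let $V$ be a component of $\C\setminus X$. There are cascades $P_n\in\cC(X)$, a closed set $Y\subset\liminf P_n^{-1}(X)$ with bounded complement, and a component $V'$ of $\C\setminus Y$, such that each compact subset of $V'$ is mapped into $V$ by $P_n$ for all large $n$.
\end{lemma}

\begin{proof}
Let $P_0$ be a nonconstant affine map with $P_0(\D)\subset V$. Given $P_n$, let $x_n$ be a point of least modulus in $P_n^{-1}(X)$, and set
$$q_n(z)=x_n-x_n\Big(1-\frac{z}{kx_n}\Big)^k,\qquad P_{n+1}=P_n\circ q_n.$$
Then $P_n\in\cC(X)$, and $P_0^{-1}\circ P_n$ fixes $0$ with derivative $1$. The latter map has no critical value in $\D$, so it has a univalent inverse branch on $\D$ fixing $0$. Koebe's one-quarter theorem gives $|x_n|\ge1/4$. On the disk of radius $|x_n|$ about $0$, the map $P_n$ omits two fixed points of $X$. Landau's theorem therefore bounds $|x_n|$ from above, independently of $n$. It follows that for some $R$ we have $|q_n(z)|\ge|z|$ whenever $|z|\ge R$, for every $n$. After increasing $R$, all $k^n$ zeros of $P_n$ lie in $B_R(0)$.

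Fix $z_0$ with $|z_0|>2R$ and let $L_n=P_n'/P_n$. Summing over the zeros of $P_n$ gives $\operatorname{Re}(z_0L_n(z_0))\ge k^n/2$, and $|L_n'(z)|\le k^n/R^2$ for $|z|\ge2R$. Hence, uniformly for bounded $w$,
$$\log\frac{P_n(z_0+w/L_n(z_0))}{P_n(z_0)}=w+O(k^{-n}).$$
By self-similarity, $X$ contains a point $P_n(z_0)e^{w_n}$ with $|w_n|\le\log|\rho|+\pi$. Rouch\'e's theorem now gives $\dist(z_0,P_n^{-1}(X))=O(k^{-n})$.

Pass to a subsequence along which the functions $\dist(\cdot,P_n^{-1}(X))$ converge, and let $Y$ be the zero set of the limit. It contains $\{|z|\ge2R\}$ and does not contain $0$. Let $V'$ be the component of $\C\setminus Y$ containing $0$. A compact connected subset of $V'$ containing $0$ misses $P_n^{-1}(X)$ for large $n$. Since $P_n(0)\in V$, it is then mapped into $V$.
\end{proof}

A \emph{pattern} consists of a finite union $A\subset\C\setminus\{0\}$ of disjoint closed Jordan domains, together with finitely many open round disks $B_1,\dots,B_l$ whose closures miss $A\cup\{0\}$. A set \emph{fits} the pattern if it is disjoint from $A$ and meets every $B_i$.

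\begin{theorem}\label{t:cascade}
Let $X$ be self-similar and let $V$ be a component of $\C\setminus X$. For every pattern there is a cascade $P\in\cC(X)$ such that
\begin{enumerate}
\item $P(A)\subset V$,
\item $P(B_i)\cap X\ne\emptyset$ for every $i$, and
\item $P(0)\in X$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $A$ is nonempty. Enlarge $A$ slightly, shrink each $B_i$, and add to the list a very small disk about $0$. It suffices to obtain (1) and (2) for the modified sets, since precomposition with a small translation then gives all three properties for the original ones.

Take $P_n$, $Y$ and $V'$ from Lemma \ref{l:solid}. Surround the components $A_j$ of $A$ by analytic Jordan domains $U_j$ with disjoint closures, none of which contains the center of any $B_i$. Let $r$ exceed the hyperbolic diameter of each $A_j$ in $U_j$. Lemma \ref{l:koebe} gives $Q\in\cC(Y)$, a domain $D$, and a hyperbolic ball $\Omega\subset D$ of radius $r$ with $Q(\Omega)\subset V'$. Let $\varphi$ map each $U_j$ conformally onto $D$, sending a point of $A_j$ to the center of $\Omega$. Then $\varphi(A)\subset\Omega$.

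By Lemma \ref{l:attain} there is $T\in\cC(\C\setminus D)$ such that $T(A)\subset\Omega$ and each $T(B_i)$ meets $\C\setminus D$. As $\C\setminus D\subset Q^{-1}(Y)$, the cascade $Q\circ T$ belongs to $\cC(Y)$. It maps $A$ into $V'$ and maps a point of each $B_i$ into $Y$. Lemma \ref{l:stable} provides cascades $Q_n\in\cC(P_n^{-1}(X))$ converging to $Q\circ T$. For large $n$, the cascade $P=P_n\circ Q_n\in\cC(X)$ satisfies (1) and (2).
\end{proof}

\section{Hausdorff distance and critical returns}

This section turns Theorem \ref{t:cascade} into a statement about magnifications. The dynamics will supply magnifications composed with rotations that we do not control. The first lemma removes those rotations.

\begin{lemma}\label{l:pattern}
Let $S\subset\Chat$ be a continuum containing $0$ and $\infty$, and let $\epsilon>0$. There are a pattern and constants $\eta,C>0$ with the following property. If $Z\subset\C$, $\alpha\in\C\setminus\{0\}$, and $\alpha Z$ fits the pattern, then $d_H(e^tZ,S)<\epsilon$ for all $t$ in some interval of length $\eta$ contained in $[\log|\alpha|-C,\log|\alpha|+C]$.
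\end{lemma}

\begin{proof}
The components of $\Chat\setminus S$ are simply connected domains in $\C\setminus\{0\}$. The compact set of points at distance at least $\epsilon/4$ from $S$ meets finitely many of them, and it can be covered by one closed Jordan domain in each. Let $A$ be the union of these Jordan domains. Let the $B_i$ be small disks about the points of a finite subset of $S\setminus\{0,\infty\}$ that is $\epsilon/4$-dense in $S$. Every set fitting this pattern $\Pi$ is within Hausdorff distance $\epsilon/2$ of $S$.

Choose $n$ such that multiplication by $e^\zeta$ moves each point of $\Chat$ by less than $\epsilon/2$ whenever $|\zeta|\le2\pi/n$. Choose $r$ such that $\Pi$ lies compactly in $\{1/r<|z|<r\}$, and put $\tau=r^2e^{2\pi i/n}$. The patterns $\tau^j\Pi$, $0\le j<n$, lie in disjoint annuli, so together they form a pattern. If $\alpha Z$ fits it, then each $\alpha\tau^{-j}Z$ fits $\Pi$. For some $j$ we have $|\arg(\alpha\tau^{-j})|\le\pi/n$. Then $d_H(e^tZ,S)<\epsilon$ for every $t$ within $\pi/n$ of $\log|\alpha\tau^{-j}|$.
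\end{proof}

Let $(f_\lambda)_{\lambda\in\Lambda}$ be a holomorphic family of rational maps of degree at least two, parametrized by a domain $\Lambda\subset\C$, such that $\infty$ is an attracting fixed point of every $f_\lambda$. Let $\omega(\lambda)$ be a critical point of $f_\lambda$ that depends holomorphically on $\lambda$. Fix an integer $b\ge1$ and define
$$v_n(\lambda)=f_\lambda^{\,n+b}(\omega(\lambda))\quad(n\ge0),\qquad \cM_\omega=\{\lambda\in\Lambda\mid\omega(\lambda)\in\cK(f_\lambda)\}.$$
The set $\cM_\omega$ is closed in $\Lambda$, and its boundary in $\Lambda$ is the set where the sequence $(v_n)$ fails to be normal. In the quadratic family we take $\omega=0$ and $b=1$, so that $v_0(c)=c$ and $\cM_\omega=\cM$.

Fix $\lambda_0\in\Lambda$, and write $f=f_{\lambda_0}$ and $v=v_0(\lambda_0)$. Let $N\subset\C$ be an open disk. An integer $n\geq0$ is a \emph{$\delta$-return to $N$} if the point $y=f^n(v)$ lies in $N$ and there are holomorphic maps $G:N\to\C$ and $H:N\to\Lambda$, with images of diameter less than $\delta$, such that
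$$f^n\circ G=\mathrm{id},\quad G(y)=v,\qquad v_n\circ H=\mathrm{id},\quad H(y)=\lambda_0.$$
We say that the return \emph{lands} at $y$. The parameter $\lambda_0$ is \emph{rich} if $\omega(\lambda_0)\in\cJ(f)$ and there is a disk $N$ containing $\omega(\lambda_0)$ with the following property: for every $\delta>0$ and every open set $O\subset N$ meeting $\cJ(f)$, some $\delta$-return to $N$ lands in $O$.

For the rest of this section, $\lambda_0$ is rich and $N$ is such a disk. Let $\cZ$ be the set of nonconstant meromorphic functions on $\C$ of the form
\begin{equation}\label{e:zalcman}
\psi(w)=\lim_{j\to\infty}f^{m_j}(z_j+\sigma_jw),\qquad z_j\to\omega(\lambda_0),\quad\sigma_j\to0,
\end{equation}
where the $\sigma_j$ are nonzero complex numbers. This set is invariant under precomposition with nonconstant affine maps. Such limits are known as Zalcman functions; Kawahira \cite{Kawahira} used them to compare the dynamical and parameter planes.

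\begin{lemma}\label{l:transfer}
Let $\psi\in\cZ$ satisfy $\psi(0)\in\cJ(f)$. There are open sets $O_j\Subset N$ meeting $\cJ(f)$, integers $m_j$, and numbers $\delta_j>0$ and $\sigma_j\ne0$ with the following property. For any choice of $\delta_j$-returns $n_j$ landing in $O_j$, the numbers
$$\alpha_j=\sigma_j/(f^{n_j})'(v),\qquad\beta_j=\sigma_j/v_{n_j}'(\lambda_0)$$
tend to $0$, and
$$f^{m_j+n_j}(v+\alpha_jw)\to\psi(w),\qquad v_{m_j+n_j}(\lambda_0+\beta_jw)\to\psi(w).$$
\end{lemma}

\begin{proof}
Write $\psi$ as in \eqref{e:zalcman}. By Hurwitz's theorem, we may move $z_j$ by $o(|\sigma_j|)$ so that $f^{m_j}(z_j)=\psi(0)$. Then $z_j\in\cJ(f)$. Let $O_j$ be the disk of radius $|\sigma_j|/j$ about $z_j$, discarding finitely many $j$ so that $O_j\Subset N$. Choose $\delta_j<1$ so small that $f_\lambda^{m_j}$ is within $1/j$ of $f^{m_j}$, uniformly on $\Chat$, when $|\lambda-\lambda_0|<\delta_j$.

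Let $y_j$, $G_j$ and $H_j$ belong to the return $n_j$. Then $\alpha_j=\sigma_jG_j'(y_j)$ and $\beta_j=\sigma_jH_j'(y_j)$, and both tend to $0$ by Cauchy's estimate. The maps
$$w\mapsto\big(G_j(y_j+\sigma_jw)-v\big)/\alpha_j$$
are univalent on disks about $0$ whose radii tend to infinity, and they fix $0$ with derivative $1$. By Koebe's distortion theorem they converge to the identity, and so do their inverses. The same reasoning applies to $H_j$. Since $y_j-z_j=o(|\sigma_j|)$, we find that both
$$f^{n_j}(v+\alpha_jw)\qquad\text{and}\qquad v_{n_j}(\lambda_0+\beta_jw)$$
have the form $z_j+\sigma_j(w+o(1))$. Apply $f^{m_j}$ to the first. To the second apply $f_\lambda^{m_j}$ with $\lambda=\lambda_0+\beta_jw$. For bounded $w$ and large $j$, this parameter lies in $H_j(N)$, and hence within $\delta_j$ of $\lambda_0$. Both limits follow.
\end{proof}

\begin{theorem}\label{t:rich}
Let $\lambda_0$ be rich. For every pattern there are an open set $O\Subset N$ meeting $\cJ(f)$ and numbers $\delta>0$ and $\sigma\neq0$ such that, for every $\delta$-return $n$ landing in $O$, the following sets fit the pattern:
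\begin{enumerate}
\item $\sigma^{-1}(f^n)'(v)\,(Z-v)$, where $Z$ is $\cJ(f)$ or $\cK(f)$, and
\item $\sigma^{-1}v_n'(\lambda_0)\,(Z-\lambda_0)$, where $Z$ is $\cM_\omega$ or $\partial\cM_\omega$.
\end{enumerate}
Consequently $\cJ(f)$ and $\cK(f)$ are universal at $v$, and $\cM_\omega$ and $\partial\cM_\omega$ are universal at $\lambda_0$.
\end{theorem}

\begin{proof}
Write $f^b(\omega(\lambda_0)+z)=v+az^k+O(z^{k+1})$, where $a\ne0$ and $k\ge2$. We use cascades built from folds of this degree $k$.

Suppose that $\psi\in\cZ$ and $\psi(0)\in\cJ(f)$. Choose returns as in Lemma \ref{l:transfer}, which is possible because $\lambda_0$ is rich, and choose $\tau_j$ with $a\tau_j^k=\alpha_j$. Then $f^b(\omega(\lambda_0)+\tau_jw)=v+\alpha_j(w^k+o(1))$, and so
$$f^{m_j+n_j+b}(\omega(\lambda_0)+\tau_jw)\to\psi(w^k).$$
Thus $\psi(w^k)$ belongs to $\cZ$. By affine invariance, $\psi\circ q\in\cZ$ whenever $\psi\in\cZ$ and $q$ is a fold with critical value in $\psi^{-1}(\cJ(f))$. By induction and \eqref{e:chain},
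\begin{equation}\label{e:closed}
\psi\in\cZ,\quad P\in\cC\big(\psi^{-1}(\cJ(f))\big)\quad\Longrightarrow\quad\psi\circ P\in\cZ.
\end{equation}

There are infinitely many repelling cycles, so some repelling periodic point $p$ lies on no critical orbit. Let $r$ be its period and $\rho$ its multiplier, and let
$$\psi(w)=\lim_{n\to\infty}f^{nr}(p+\rho^{-n}w)$$
be its Poincar\'e function. Since $\omega(\lambda_0)\in\cJ(f)$, there are points $z_j\to\omega(\lambda_0)$ and integers $l_j$ with $f^{l_j}(z_j)=p$. The derivative $d_j=(f^{l_j})'(z_j)$ is nonzero, and $f^{l_j+nr}(z_j+\rho^{-n}w/d_j)\to\psi(w)$ as $n\to\infty$. A diagonal argument gives $\psi\in\cZ$. The set $X=\psi^{-1}(\cJ(f))$ satisfies $\rho X=X$, and it is self-similar because $\cJ(f)$ is perfect. As $p\in\partial\cL(f)$, some component $V$ of $\C\setminus X$ is mapped by $\psi$ into $\cL(f)$.

Let $P$ be given by Theorem \ref{t:cascade}, and put $g=\psi\circ P$. By \eqref{e:closed}, $g\in\cZ$. Also $g(0)\in\cJ(f)$, so Lemma \ref{l:transfer} applies to $g$. Consider any choice of returns in that lemma.

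The compact set $g(A)$ lies in $\cL(f)$, and the condition $z\in\cL(f_\lambda)$ is open in $(\lambda,z)$. For large $j$, therefore, $v+\alpha_jA$ misses $\cK(f)$ and $\lambda_0+\beta_jA$ misses $\cM_\omega$. Each open set $g(B_i)$ meets $\cJ(f)$, so it contains both a point of $\cL(f)$ and a repelling periodic point. Let $p_i(\lambda)$ be the holomorphic continuation of the latter. Hurwitz's theorem, applied to
$$v_{m_j+n_j}(\lambda_0+\beta_jw)-p_i(\lambda_0+\beta_jw),$$
shows that $\lambda_0+\beta_jB_i$ meets $\cM_\omega$ for large $j$. This disk also meets the complement of $\cM_\omega$, so it meets $\partial\cM_\omega$. In the same way $v+\alpha_jB_i$ meets $\cJ(f)$.

Thus the four sets fit the pattern for large $j$, however the returns are chosen. It follows that for some $j$ they fit for \emph{every} $\delta_j$-return landing in $O_j$; otherwise we could choose a failing return for each $j$. Take $(O,\delta,\sigma)=(O_j,\delta_j,\sigma_j)$ for this $j$.

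Finally, there are $\delta'$-returns $n$ landing in $O$ for arbitrarily small $\delta'$. By Cauchy's estimate, $|(f^n)'(v)|$ and $|v_n'(\lambda_0)|$ tend to infinity as $\delta'\to0$. Universality now follows from Lemma \ref{l:pattern}.
\end{proof}

\section{Bifurcation loci}

The \emph{bifurcation locus} $\Bif\subset\Lambda$ of a holomorphic family is the set of parameters near which the Julia set does not move holomorphically. We use two standard facts \cite{McMullenBook,McMullenUniversal}. First, $\Bif$ is closed in $\Lambda$ and has no isolated points. Second, on an open set where the critical points are given by holomorphic functions, $\Bif$ is the set where some critical orbit fails to form a normal family. In our setting, this is the union of the sets $\partial\cM_\omega$.

\begin{theorem}\label{t:bif}
Let $(f_\lambda)_{\lambda\in\Lambda}$ be a holomorphic family of rational maps of degree at least two, parametrized by a domain $\Lambda\subset\C$, such that $\infty$ is an attracting fixed point of every $f_\lambda$. For every $\lambda$ in a residual subset of $\Bif$,
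\begin{enumerate}
\item $\Bif$ is universal at $\lambda$, and
\item $\cJ(f_\lambda)$ and $\cK(f_\lambda)$ are universal at some point of a critical orbit of $f_\lambda$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem \ref{t:rich}, it suffices to find, in any open set meeting $\Bif$, a disk $W$ meeting $\Bif$ and a choice of $\omega$ and $b$ on $W$ such that $\Bif\cap W=\partial\cM_\omega$ and rich parameters are residual in this set.

\emph{Choice of the critical point.} Away from a discrete set of parameters, the critical points are locally given by holomorphic functions. One of the finitely many closed sets $\partial\cM_\omega$ has interior relative to $\Bif$. Hence there are a disk $W$ and a critical point $\omega$ on it with $\Bif\cap W=\partial\cM_\omega\neq\emptyset$. In particular, $\omega$ is not identically periodic or preperiodic. If $\omega$ is identically a forward image of another critical point, replace it by that point. This does not change $\cM_\omega$, and it can happen only finitely many times. Next choose $b$ so large that no $v_n$ is identically a critical point. Let $\mathcal E$ be the set of $\lambda\in W$ for which $\omega(\lambda)$ lies on the orbit of a critical value, or some $v_n(\lambda)$ is critical. This set is countable. Fix $\lambda_0\in(\Bif\cap W)\setminus\mathcal E$.

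\emph{A Cantor repeller.} Let $p$ be a repelling periodic point of $f_{\lambda_0}$ lying on no critical orbit, and let $\Delta$ be a small disk about $p$. It contains an iterated preimage $p'\ne p$ of $p$, of order divisible by the period, and an iterated preimage $p''$ of $\omega(\lambda_0)$. The three points are distinct, and the iterates in question are unramified at $p'$ and $p''$. Composing with a high power of the inverse branch that fixes $p$, we obtain two branches $g_0,g_1$ of some $f_{\lambda_0}^{-r}$, which map $\overline\Delta$ close to $p$ and $p'$ respectively. We also obtain a branch $h$ of some $f_{\lambda_0}^{-r'}$, which maps the closure of a small disk $N^+$ about $\omega(\lambda_0)$ close to $p''$.

Let $N$ be the disk concentric with $N^+$ of half the radius. Shrink $W$ about $\lambda_0$ so that $\omega(W)\subset N$ and the three branches persist as holomorphic families $g_{0,\lambda}$, $g_{1,\lambda}$, $h_\lambda$, with images in three fixed disjoint compact subsets of $\Delta$. For a sequence $\mathbf i\in\{0,1\}^{\mathbb N}$, the compositions
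$$g_{\mathbf i,n,\lambda}=g_{i_1,\lambda}\circ\dots\circ g_{i_n,\lambda}$$
contract $\Delta$ exponentially fast to a point $z_{\mathbf i}(\lambda)\in\cJ(f_\lambda)$. The functions $z_{\mathbf i}$ are holomorphic and have disjoint graphs.

Let $\Theta$ be the set of $\lambda\in W\setminus\mathcal E$ such that $v_\ell(\lambda)=z_{\mathbf i}(\lambda)$ for some $\ell$ and $\mathbf i$. Consider an open subset of $W$ meeting $\Bif$. By Montel's theorem, for all but at most two sequences $\mathbf i$, this equation has a solution there for some $\ell$. A given $\lambda$ accounts for only countably many $\mathbf i$, and $\mathcal E$ is countable. Hence $\Theta$ meets every such open set.

\emph{Construction of returns.} Let $\lambda_1\in\Theta$, with corresponding $\ell$ and $\mathbf i$. Since $W\not\subset\cM_\omega$, there are $a\ne0$ and $s\ge1$ with
$$v_\ell(\lambda)-z_{\mathbf i}(\lambda)=a(\lambda-\lambda_1)^s+O(|\lambda-\lambda_1|^{s+1}).$$
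Let $d_n(\lambda)$ be the derivative of $g_{\mathbf i,n,\lambda}$ at the preimage of $z_{\mathbf i}(\lambda)$. It is exponentially small. It is also a product of $n$ holomorphic factors that are uniformly bounded away from $0$ and $\infty$ near $\lambda_1$, so $d_n'/d_n=O(n)$ there. Choose $\sigma_n$ with $a\sigma_n^s=d_n(\lambda_1)$. Then $n\sigma_n\to0$, and hence $d_n(\lambda_1+\sigma_nw)/d_n(\lambda_1)\to1$.

By Koebe's distortion theorem, the functions
$$\Gamma_n(\lambda,z)=\big(g_{\mathbf i,n,\lambda}(z)-z_{\mathbf i}(\lambda)\big)/d_n(\lambda)$$
are locally uniformly bounded on $W\times\Delta$. Pass to a subsequence that converges, and let $\Gamma$ be the limit at $\lambda=\lambda_1$. It is univalent on $\Delta$. Its zero lies in the closure of the image of $g_{0,\lambda_1}$ or $g_{1,\lambda_1}$, and so outside $h_{\lambda_1}(N^+)$. For $y\in N^+$, consider the equation
\begin{equation}\label{e:return}
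v_\ell(\lambda)=g_{\mathbf i,n,\lambda}(h_\lambda(y)),\qquad\lambda=\lambda_1+\sigma_nw.
\end{equation}
After we subtract $z_{\mathbf i}(\lambda)$ and divide by $d_n(\lambda)$, its two sides converge to those of the equation $w^s=\Gamma(h_{\lambda_1}(y))$. The right side of the limit equation has no zeros, so this equation has a simple root depending holomorphically on $y\in N^+$. By Hurwitz's theorem, for large $n$ equation \eqref{e:return} has a holomorphic solution $\lambda=H_n(y)$ on $N$, and $H_n\to\lambda_1$ uniformly.

With $m=\ell+nr+r'$, we have $v_m\circ H_n=\mathrm{id}$. Since $\lambda_1\notin\mathcal E$, the map $f_\lambda^\ell$ is univalent on a fixed neighborhood of $v_0(\lambda_1)$ for $\lambda$ near $\lambda_1$. For $\lambda=H_n(y)$, composing its inverse with $g_{\mathbf i,n,\lambda}\circ h_\lambda$ gives a branch of $f_\lambda^{-m}$ on $N$ that sends $y$ to $v_0(\lambda)$. Thus, for any $\delta>0$ and all large $n$ in the subsequence, $m$ is a $\delta$-return to $N$ at every parameter $H_n(y)$, and it lands at $y$.

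Let $O\subset N$ be a disk meeting $\cJ(f_{\lambda_1})$. It contains a point of $\cL(f_{\lambda_1})$, so $H_n(O)\not\subset\cM_\omega$ for large $n$. It also contains a repelling periodic point $x(\lambda_1)$. For large $n$ the nearly constant map $x\circ H_n$ has a fixed point in $O$, so $H_n(O)$ meets $\cM_\omega$. Therefore the connected open set $H_n(O)$ meets $\Bif$. Such disks $O$ exist, because $\omega(\lambda_1)\in N\cap\cJ(f_{\lambda_1})$. Hence $\lambda_1\in\Bif$, and $\Theta$ is a dense subset of $\Bif\cap W$.

\emph{The Baire argument.} For a disk $O\subset N$, the condition $O\cap\cJ(f_\lambda)\ne\emptyset$ is open in $\lambda$, because repelling cycles persist. Consider the parameters in $\Bif\cap W$ that satisfy this condition but have no $\delta$-return landing in $O$. By the previous step, they form a nowhere dense subset of $\Bif\cap W$. Remove these subsets for all $O$ in a countable base and all $\delta=1/j$. The condition $\dist(\omega(\lambda),\cJ(f_\lambda))<1/j$ is also open, and it holds on $\Theta$. Remove the nowhere dense sets where it fails. All remaining parameters are rich.
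\end{proof}

For the quadratic family, the proof shows that a generic $c\in\partial\cM$ is rich. Hence $\cM$, $\partial\cM$ and $\cJ(f_c)$ are all universal at $c$.

\section{The Mandelbrot set}

For $c\in\cM$, put $f=f_c$, $c_n=f^n(c)$ and $D_n=(f^n)'(c)$. Note that $|c_n|\le2$. Let $\mu$ be the harmonic measure of $\cJ(f)$. By \cite{Brolin}, it is invariant and ergodic, its support is $\cJ(f)$, and each univalent branch of $f^{-\ell}$ multiplies it by $2^{-\ell}$. Moreover $\int\log|2z|\,d\mu=\log2$.

We use the following description of typical parameters. Parts (1) and (2) come from the work of Graczyk--\'Swi\c atek and Smirnov \cite{GS1,GS2,Smirnov}; see also \cite[\S1]{GS4}. Part (3) follows from (2) and Levin's theorem \cite{Levin} that this sum is nonzero whenever it converges absolutely.

\begin{theorem}\label{t:typical}
For almost every $c\in\partial\cM$ with respect to harmonic measure,
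\begin{enumerate}
\item the measures $\frac1n\sum_{j<n}\delta_{c_j}$ converge weakly to $\mu$,
\item $\frac1n\log|D_n|\to\log2$, and
\item the sums $T_n=\sum_{j=0}^n1/D_j$ converge to a nonzero limit.
\end{enumerate}
\end{theorem}

Fix a parameter $c$ with these three properties. By (2), no $c_j$ is zero and $0\in\cJ(f)$. Define
$$a_m=\sum_{j<m}\frac{|D_j|}{|2c_j|},\qquad s_m=\frac{a_m}{|D_m|}.$$

\begin{lemma}\label{l:distortion}
There is $\kappa>0$ such that, for all large $m$, each of the maps $f^m$ and $v_m$ has a holomorphic inverse branch on $B_{\kappa/s_m}(c_m)$ sending $c_m$ to $c$. The diameters of the images of these branches tend to $0$. Moreover $v_m'(c)=D_mT_m$.
\end{lemma}

\begin{proof}
Write $f_{c+t}^{\,j}(c+u)=c_j+D_jy_j$. Then
$$y_0=u,\qquad y_{j+1}=y_j+\frac{D_j}{2c_j}\,y_j^2+\frac{t}{D_{j+1}}.$$
Let $\Sigma=\sum_{j\ge0}1/|D_j|$, and suppose that $|u|,|t|\le1/(4\Sigma a_m)$. By induction, for $j\le m$,
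$$|y_j|\le\frac{\Sigma}{4\Sigma a_m}+a_m\Big(\frac1{2a_m}\Big)^2=\frac1{2a_m}.$$
The map $f^m$ corresponds to $t=0$, and the map $v_m$ to $t=u$. In these two cases, regard $a_my_m$ as a function of $\zeta=a_mu$ on the disk $|\zeta|<1/(4\Sigma)$. It is bounded by $1/2$ and vanishes at $0$, where its derivative is $1$ or $T_m$ respectively. Since $T_m$ has a nonzero limit, for large $m$ both functions have inverse branches on a disk $B_\kappa(0)$ independent of $m$. The lemma follows, as $a_m\to\infty$.
\end{proof}

\begin{lemma}\label{l:tight}
The upper density of $\{m\mid s_m>L\}$ tends to $0$ as $L\to\infty$.
\end{lemma}

\begin{proof}
The points $(c_m,s_m)$ form an orbit of the continuous self-map
$$F(z,s)=\Big(f(z),\ \frac{s}{|2z|}+\frac1{|2z|^2}\Big)$$
of the compact space $\cJ(f)\times[0,\infty]$. The second coordinate is taken to be $\infty$ if $z=0$ or $s=\infty$. Suppose that the lemma fails. Then some subsequence of the empirical measures of this orbit converges to an $F$-invariant measure $\nu$ that gives mass $\theta>0$ to $\{s=\infty\}$. The projection of $\nu$ to $\cJ(f)$ is $\mu$. The part of $\nu$ on $\{s=\infty\}$ projects to an $f$-invariant measure dominated by $\mu$, which equals $\theta\mu$ by ergodicity.

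For $L\ge1$ let
$$\Phi_L(z,s)=\log\frac{L+s/|2z|+1/|2z|^2}{L+s},\qquad\Phi_L(z,\infty)=-\log|2z|.$$
This function is continuous where $z\neq0$. It satisfies $|\Phi_L|\le C+2\big|\log|2z|\big|$ with an absolute constant $C$. Its sums along the orbit telescope:
$$\sum_{m<n}\Phi_L(c_m,s_m)=\log(L+s_n)-\log L\ge0.$$
By Theorem \ref{t:typical}, the averages along $(c_m)$ of $\log|2z|$, and of each of its truncations from below, converge to the corresponding integrals against $\mu$. So $\log|2z|$ is uniformly integrable for the empirical measures, and we may pass to the limit to get $\int\Phi_L\,d\nu\ge0$. As $L\to\infty$, the function $\Phi_L$ tends to $0$ wherever $s<\infty$ and $z\neq0$. Dominated convergence gives
$$0\le-\theta\int\log|2z|\,d\mu=-\theta\log2,$$
a contradiction.
\end{proof}

\begin{lemma}\label{l:returns}
There is a disk $N$ about $0$ with the following property. For each open set $O\subset N$ meeting $\cJ(f)$, there are an integer $\ell$ and a set $I\subset\mathbb N$ of positive lower density such that
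\begin{enumerate}
\item $s_m$ and $\log|D_{m+\ell}/D_m|$ are bounded for $m\in I$, and
\item for each $\delta>0$ and all large $m\in I$, the integer $m+\ell$ is a $\delta$-return to $N$ landing in $O$.
\end{enumerate}
In particular, $c$ is rich.
\end{lemma}

\begin{proof}
Choose $r\in(0,1/2)$ such that $B_{4r}(0)$ contains neither $c_0$ nor $c_1$, and put $N=B_r(0)$. We count inverse branches as in \cite{LyubichEntropy}. Let $u_\ell$ be the number of holomorphic branches of $f^{-\ell}$ on $B_{4r}(0)$. Their images are disjoint, so at most one of them contains $c$. Thus $u_2=4$ and $u_{\ell+1}\ge2(u_\ell-1)$, which gives $u_\ell\ge2^{\ell-1}+2$ for $\ell\geq2$. All of the images lie in $B_2(0)$. Hence at least $2^{\ell-2}$ branches $g$ have an image of area $O(2^{-\ell})$, and for these $g(B_{2r}(0))$ has diameter $O(2^{-\ell/2})$. Call these branches \emph{good}. The union $O_\ell$ of the sets $g(O)$ over the good branches is open, and $\mu(O_\ell)\ge\mu(O)/4>0$.

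By Lemma \ref{l:tight}, choose $L$ such that $\{m\mid s_m>L\}$ has upper density less than $\mu(O)/8$. Then choose $\ell$ such that $g(B_{2r}(0))$ has diameter less than $\kappa/L$ for every good branch $g$. By Theorem \ref{t:typical}(1), the set
$$I=\{m\geq1\mid c_m\in O_\ell,\ s_m\le L\}$$
has lower density at least $\mu(O)/8$. For $m\in I$, let $g$ be the good branch with $c_m\in g(O)$. Then $c_{m+\ell}\in O$ and $D_{m+\ell}/D_m=1/g'(c_{m+\ell})$. There are finitely many branches, so (1) holds.

Let $G_m$ and $H_m$ be the inverse branches of $f^m$ and $v_m$ from Lemma \ref{l:distortion}. Both are defined on $g(B_{2r}(0))$. The map $G=G_m\circ g$ is a branch of $f^{-m-\ell}$ sending $c_{m+\ell}$ to $c$. The map
$$\phi_m(y)=v_{m+\ell}(H_m(g(y)))=f^{\ell}_{H_m(g(y))}(g(y))$$
fixes $c_{m+\ell}$, and it converges to the identity uniformly on $B_{2r}(0)$ as $m\to\infty$ in $I$. For large $m$ it therefore has an inverse $N\to B_{2r}(0)$ fixing $c_{m+\ell}$. The maps $G$ and $H=H_m\circ g\circ\phi_m^{-1}$ prove (2).
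\end{proof}

\begin{theorem}\label{t:main}
For almost every $c\in\partial\cM$ with respect to harmonic measure, the following holds when $Z$ is any one of the sets $\cM$, $\partial\cM$ and $\cJ(f_c)$.
\begin{enumerate}
\item The Hausdorff limit points of $e^t(Z-c)$ as $t\to+\infty$ are exactly the continua in $\Chat$ that contain $0$ and $\infty$.
\item For every such continuum $S$ and every $\epsilon>0$,
$$\liminf_{\tau\to\infty}\ \frac1\tau\,\operatorname{Leb}\big\{t\in[0,\tau]\ \big|\ d_H\big(e^t(Z-c),S\big)<\epsilon\big\}>0.$$
\end{enumerate}
\end{theorem}

\begin{proof}
Let $c$ be as in Theorem \ref{t:typical}. The set $\cM$ is a full continuum \cite{DH}, so in each case $Z$ is a nondegenerate continuum containing $c$. Every limit point is therefore a continuum containing $0$ and $\infty$. It remains to prove (2).

Take the pattern given by Lemma \ref{l:pattern} for $S$ and $\epsilon$. Take $O$, $\delta$ and $\sigma$ from Theorem \ref{t:rich}, and then $\ell$ and $I$ from Lemma \ref{l:returns}. For each large $m\in I$, the set $\alpha_m(Z-c)$ fits the pattern, where $\alpha_m=D_{m+\ell}/\sigma$ for the Julia set and $\alpha_m=D_{m+\ell}T_{m+\ell}/\sigma$ in the other two cases. In every case $\log|\alpha_m|=\log|D_m|+O(1)$. So $d_H(e^t(Z-c),S)<\epsilon$ for all $t$ in an interval $E_m$ of fixed length $\eta$, lying within bounded distance of $\log|D_m|$.

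These intervals have bounded overlap. Indeed, if $L$ bounds $s_m$ on $I$, then
$$\sum_{j<m}|D_j|\le4a_m\le4L|D_m|\qquad(m\in I).$$
Hence an interval of length one contains $\log|D_m|$ for at most $4eL+1$ indices $m\in I$, as we see by taking $m$ to be the largest of them. Finally, $\log|D_m|\sim m\log2$. So $E_m\subset[0,\tau]$ for all $m\in I$ with $m\le\tau$, apart from a bounded number of exceptions. Since $I$ has positive lower density, (2) follows.
\end{proof}

\begin{corollary}\label{c:mobius}
Let $Z$ be $\cM$, or $\cJ(f_c)$ for a fixed $c$ as in Theorem \ref{t:main}. A nonempty compact set $S\subset\Chat$ is a Hausdorff limit of M\"obius images of $Z$ if and only if it is connected. If $S$ is connected and contains $\infty$, affine images suffice.
\end{corollary}

\begin{proof}
Limits of continua are connected, and single points are limits of affine images of $Z$. If $S$ is a nondegenerate continuum, move two of its points to $0$ and $\infty$ by a M\"obius map, which can be taken affine when $\infty\in S$. Now apply Theorem \ref{t:main}.
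\end{proof}

\section{Discussion}

The approximation theorem of \cite{Lindsey} was completed by Lindsey and Younsi \cite{LY}, who characterized the sets approximable by polynomial filled Julia sets and pointed out the link with Hilbert's lemniscate theorem. Versions for dendrites and for rational maps appear in \cite{BP,BEL,FHLT}. In all of these papers the degree grows with the accuracy. By Corollary \ref{c:mobius}, the M\"obius conjugates of a single quadratic polynomial already approximate every Jordan curve. If an arc joining the curve to $\infty$ is added to the shape, the conjugates can be taken to be polynomials.

Several particular limits of magnifications of $\cM$ were known. Tan Lei \cite{Tan} proved that $\cM$ is asymptotically self-similar, and similar to the Julia set, at each Misiurewicz parameter. The similarity with the Julia set was extended to non-recurrent parameters by Rivera-Letelier \cite{RL}, and to harmonically typical parameters by Graczyk and \'Swi\c atek \cite{GS3}. Lyubich \cite{LyubichHairy} proved Milnor's conjecture \cite{MilnorHairy} that the magnifications at the Feigenbaum point fill the plane. McMullen \cite{McMullenUniversal} found copies of the boundary of $\cM$, or of one of its higher degree analogues, in every nonempty bifurcation locus. Quasiconformal copies of Cantor Julia sets were found in $\partial\cM$ in \cite{DBDS,KK}. Each of these results exhibits shapes of a specific kind, whereas Theorem \ref{t:main} determines all of the limits.

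The closest precedent at typical parameters is \cite{GS4}, where Graczyk and \'Swi\c atek find increasingly dense ``hedgehog'' layers of $\partial\cM$ around almost every point. They also note that at many scales $r$, some disk of radius $\beta r$ centered in $B_r(c)$ misses $\partial\cM$, provided that $\beta<1/2$. They leave open the range $1/2<\beta<1$. Taking $S=[0,\infty]$ in Theorem \ref{t:main} shows that every $\beta<1$ occurs, at a set of scales of positive lower logarithmic density.

Two further ideas used here have earlier sources. That a close return to the critical point replaces a picture by its preimage under squaring is familiar from computer explorations of $\cM$, where the technique is called Julia morphing, and it underlies the nested decorations of \cite{DBDS,KK}. Comerford and Staniszewski \cite{CS} approximated arbitrary univalent functions by compositions of quadratic polynomials in non-autonomous iteration, where the polynomials may be chosen freely. The additional requirement in Theorem \ref{t:cascade} is that every critical value lie in a prescribed set, and this is what allows the iterates of one map to realize the composition.

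\bigskip
\noindent\textbf{Question.} For almost every $c$, do the sets $e^t(\cM-c)$ equidistribute with respect to a probability measure on the space of continua containing $0$ and $\infty$? By Theorem \ref{t:main}, such a measure would have full support.

\bigskip
The proof of Theorem \ref{t:cascade} takes several limits in succession, and it gives no useful bound on the number of folds.

\bigskip
\noindent\textbf{Question.} As a function of $\epsilon$, how much magnification is needed before every continuum containing $0$ and $\infty$ can be seen, to accuracy $\epsilon$, somewhere in $\cM$?

\end{document}
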